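\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}

\title{Polynomial propagation for the fractional Fisher--KPP equation with Wright--Fisher noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Fisher--KPP equation with a fractional Laplacian, Cabr\'e and Roquejoffre \cite{CR13} showed that fronts advance exponentially fast. When the noise of a finite population is added, both a constant speed and a power law have been predicted. We settle the question for the equation on $\R$ with Wright--Fisher white noise, for every index $\alpha\in(1,2)$ and every noise strength $\sigma>0$. The position of the front, divided by $(2c_\alpha t/\sigma^2)^{1/(\alpha-1)}$, converges in law to a nondegenerate random variable, and its expectation converges as well. Moreover, the whole rescaled profile converges to the indicator function of a ball in a self-similar first-passage metric whose law depends only on $\alpha$.
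\end{abstract}

\section{Introduction}

The Fisher--KPP equation with Wright--Fisher noise describes the frequency $u_t(x)=u(t,x)$ of a favoured gene in a population of finite density on the line. If individuals move as symmetric $\alpha$-stable processes, it reads
\begin{equation}\label{spde}
\partial_t u=\Delta_\alpha u+u(1-u)+\sigma\sqrt{u(1-u)}\,\dot W .
\end{equation}
Here $\dot W$ is a space-time white noise, $\sigma>0$, and $\Delta_\alpha=-(-\Delta)^{\alpha/2}$ is given by
\[
\Delta_\alpha f(x)=c_\alpha\int_0^\infty\big(f(x+z)+f(x-z)-2f(x)\big)\frac{dz}{z^{1+\alpha}} .
\]
White noise requires $\alpha>1$, and we fix $\alpha\in(1,2)$. A solution is a $[0,1]$-valued mild solution on a filtered space $(\Omega,\cF,\cF_t,\P)$ that is continuous on $(0,\infty)\times\R$. Solutions are constructed in the usual way, by Lipschitz approximation of the square root (see \cite{Shi94,MMR21} for $\alpha=2$). Our results hold for every solution, and uniqueness is never used.

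Write $\la f,g\ra=\int fg\,dx$. If $t\mapsto\psi_t$ is continuous and piecewise $C^1$ with values in $W^{2,1}(\R)$, then
\begin{equation}\label{MP}
\begin{gathered}
M_t(\psi)=\la u_t,\psi_t\ra-\la u_0,\psi_0\ra-\int_0^t\Big(\la u_r,\partial_r\psi_r+\Delta_\alpha\psi_r\ra+\la u_r(1-u_r),\psi_r\ra\Big)dr\\
\text{is a continuous martingale with }\ [M(\psi)]_t=\sigma^2\int_0^t\la u_r(1-u_r),\psi_r^2\ra\,dr .
\end{gathered}
\end{equation}
We consider measurable initial data $u_0:\R\to[0,1]$ of two kinds. For some $R>0$, either
\begin{itemize}
\item $u_0$ is \emph{front-like}: $u_0=1$ on $(-\infty,-R]$ and $u_0=0$ on $[R,\infty)$. We then set $B_0=(-\infty,0]$.
\item $u_0$ is \emph{localized}: $u_0=0$ outside $[-R,R]$. We then set $B_0=\{0\}$.
\end{itemize}
The position of the front is measured by the invaded mass
\[
X_t=\int\big(u_t(x)-\one_{B_0}(x)\big)\,dx .
\]

For Brownian dispersal, the front has a finite deterministic speed for every $\sigma$ \cite{MS95,MMR21}, and weak noise lowers this speed only by an amount of order $|\log\sigma|^{-2}$ \cite{MMQ11}. Jumps change the picture already without noise.

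\begin{thmx}[Cabr\'e--Roquejoffre \cite{CR13}]\label{tA}
Let $\sigma=0$ and let $u_0$ be localized with $\int u_0>0$. As $t\to\infty$, $u_t\to1$ uniformly on $\{|x|\le e^{ct}\}$ if $c<1/(1+\alpha)$, and $u_t\to0$ uniformly on $\{|x|\ge e^{ct}\}$ if $c>1/(1+\alpha)$. For monotone front-like data the critical rate is $1/\alpha$.
\end{thmx}

The exponential rate comes from the growth of tiny densities far ahead of the front, and these are exactly what the noise should destroy. Predictions of what remains disagree. Brockmann and Hufnagel \cite{BH07} argued, from a cutoff approximation and simulations, that fluctuations restore a constant speed. Hallatschek and Fisher \cite{HF14} predicted growth like $t^{1/(\alpha-1)}$ for outbreaks with the same dispersal tails. Acceleration is also seen in the lattice simulations of \cite{JS15}, in line with Mollison's finite variance criterion for simple epidemics \cite{Mol72}. The closest rigorous result concerns first-passage percolation.

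\begin{thmx}[Chatterjee--Dey \cite{CD16}]\label{tB}
Give the pairs $\{i,j\}\subset\Z$ independent exponential passage times with rates $|i-j|^{-1-\alpha}$, where $\alpha\in(1,2)$. Then the set reached from the origin by time $t$ has diameter $t^{1/(\alpha-1)+o(1)}$ in probability.
\end{thmx}

In Theorem \ref{tB} every jump founds a colony, and an occupied site stays occupied. Neither is true for \eqref{spde}: mass is sent everywhere at all times, the noise removes nearly all of it, and invaded regions can be lost again. Recent work on stochastic equations with jumps has dealt with their supports \cite{HM22,HM26,HO26}. To our knowledge the growth rate of $X_t$ has remained open, and we know of no limit in distribution even in the setting of Theorem \ref{tB}.

In this paper we find the growth rate, the dependence of the prefactor on $\sigma$, and the limit law of the entire profile. Set
\[
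\gamma=\alpha-1,\qquad N=\frac2{\sigma^2},\qquad \beta=Nc_\alpha,\qquad q=1-\exp\Big(-N\int u_0\Big),
\]
so that $q=1$ for front-like data.

Let $\Pi$ be a Poisson process on $\{(x,y,w):x<y,\ w>0\}$ with intensity $|x-y|^{-1-\alpha}dx\,dy\,dw$. A point of $\Pi$ is an undirected \emph{edge} between $x$ and $y$, with length $|x-y|$ and weight $w$. A \emph{route} $\pi$ from $x$ to $y$ is a finite sequence of $n\ge0$ oriented edges $x_i\to y_i$. With $y_0=x$ and $x_{n+1}=y$, its \emph{gaps} have lengths $g_i=|y_i-x_{i+1}|$, $0\le i\le n$. Let $w(\pi)$ be the total weight of the edges and $g(\pi)=\sum_i g_i$. Define
\begin{equation}\label{D}
D_\lambda(x,y)=\inf_\pi\big(w(\pi)+\lambda g(\pi)\big),\qquad D(x,y)=\lim_{\lambda\uparrow\infty}D_\lambda(x,y).
\end{equation}
Define $D_\lambda(x,B_0)$ and $D(x,B_0)$ in the same way, using routes that end in $B_0$, and put
\[
B_t=\{x\in\R: D(x,B_0)\le t\},\qquad t>0 .
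\]
The map $(x,y,w)\mapsto(rx,ry,r^\gamma w)$ preserves the law of $\Pi$, so $B_t$ has the law of $t^{1/\gamma}B_1$. Let $\chi$ be independent of $\Pi$, with $\P(\chi=1)=q=1-\P(\chi=0)$.

\begin{theorem}\label{t1}
Let $\alpha\in(1,2)$ and $\sigma>0$, and let $u$ solve \eqref{spde} with front-like or localized data. Put $\ell=(\beta T)^{1/\gamma}$ and $U_T(t,x)=u(Tt,\ell x)$. For any $t_1,\dots,t_k>0$, as $T\to\infty$,
\[
\big(U_T(t_i,\cdot)-\one_{B_0}\big)_{i\le k}\ \Longrightarrow\ \big(\chi\one_{B_{t_i}}-\one_{B_0}\big)_{i\le k}\qquad\text{in law in }L^1(\R)^k .
\]
\end{theorem}

For the position of the front this gives the following. Let $\Xi$ be the Lebesgue measure of $B_1\setminus B_0$.

\begin{theorem}\label{t2}
Under the same assumptions, as $t\to\infty$,
\[
\frac{X_t}{(2c_\alpha t/\sigma^2)^{1/(\alpha-1)}}\Longrightarrow\chi\,\Xi,\qquad
\frac{\E X_t}{(2c_\alpha t/\sigma^2)^{1/(\alpha-1)}}\longrightarrow q\,\E\Xi .
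\]
The random variable $\Xi$ is a.s.\ positive, has finite mean, and is unbounded.
\end{theorem}

\begin{remark}
Thus noise of any strength turns exponential propagation into a power law, and no noise is strong enough to give a finite speed. Since $\Xi$ is not constant, $X_t$ obeys no law of large numbers. For the reaction term $su(1-u)$, $s>0$, a change of scale gives the same results with $N=2s/\sigma^2$. We do not obtain a closed formula for the law of $\Xi$.
\end{remark}

The heuristic for the proof resembles an argument of Hong and Mytnik \cite{HM22}, who trace the underlying decomposition to \cite{MMQ11}. To study the support of a stable superprocess, they regard the mass that jumps out of a ball as an immigration with an explicit density $\dot A_t$. They then compare the total mass of the immigrants with a squared Bessel process, whose zeros are times of compact support. We borrow the notion of an immigration density and consider a region that has not yet been invaded. While $u$ is small there, its mass $Z$ approximately solves
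\[
dZ_t=(\dot A_t+Z_t)\,dt+\sigma\sqrt{Z_t}\,d\mathsf B_t ,
\]
where $\mathsf B$ is a Brownian motion and $\dot A_t$ is the flux of jumps from the invaded set. This is their equation with a growth term added. In place of its zeros, we count the excursions that never return to zero. Since $\exp(-NZ_t+N\int_0^t\dot A_r\,dr)$ is a martingale, they occur at rate $N\dot A_t$. So a point $x$ of the invaded set should found a colony at $y$ at rate $\beta|x-y|^{-1-\alpha}dx\,dy$.

We make this rigorous by two inequalities that compare $u$, from above and from below, with a growth chain on $\Z$ whose jump rate is arbitrarily close to $\beta$. We then show that the chain has a scaling limit which forgets all its other parameters. The exponential functionals we use are familiar from the self-duality of such models \cite{AS05}. The binary construction in Lemma \ref{lbin} is adapted from \cite{Bis04,CD16,HF14}, and a related metric built on Poisson edges appears in critical long-range percolation \cite{DFH23}.

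\medskip
\noindent{\bf Organization of the paper.} Section \ref{s2} introduces the growth chain and derives the theorems from four lemmas about it. Section \ref{s3} proves the two comparison lemmas, and Section \ref{s4} proves the convergence of the chain. Two elementary estimates are left to the appendices.

\medskip
\noindent{\bf Notation and convention on constants.} The letters $C,c$ denote positive constants that may vary between occurrences. They may depend on fixed parameters, but never on $T$, which is always taken large. The semigroup generated by $\Delta_\alpha$ is $P_t$, and its density is $p_t$.

\section{Proof of the main results}\label{s2}

\subsection{Comparison with a growth chain}

The chain has parameters $K\ge1$, $\tau>0$, $b>0$, an integer $m\ge2$, and an interval $\Lambda\subset\Z$. Divide $\R$ into the cells $I_j=[(j-\frac12)K,(j+\frac12)K)$ and write
\[
\bar u_t(j)=\frac1K\int_{I_j}u_t,\qquad I(S)=\bigcup_{j\in S}I_j,\qquad J_{ij}=\int_{I_i}\int_{I_j}\frac{dx\,dy}{|x-y|^{1+\alpha}} .
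\]
Put $J(S,Y)=\sum_{i\in S,\,j\in Y}J_{ij}$ and $S^+=\{j\in\Lambda:\dist(j,S)\le m\}$.

From a finite set $S\subset\Lambda$ the chain moves to a random finite set $S'$. This set contains $S^+$, and it contains each $j\in\Lambda\setminus S^+$ independently with probability $1-e^{-b\tau J(S,j)}$. The chain is independent of $u$, and $\hat\E$ denotes the average over the chain alone.

Give the pairs in $\Lambda$ independent passage times $\omega_{ij}\in\{1,2,\dots\}$, with $\omega_{ij}=1$ if $|i-j|\le m$ and $\P(\omega_{ij}>n)=e^{-nb\tau J_{ij}}$ otherwise. Let $d$ be the resulting first-passage metric on $\Lambda$. Suppose that the chain starts empty, and that finite sets $S_i$ are added to it when $n_i$ steps remain. By the lack of memory of geometric variables, its final state has the law of
\begin{equation}\label{final}
S_*=\bigcup_i\{j\in\Lambda:d(S_i,j)\le n_i\}.
\end{equation}

Recall that $\ell=(\beta T)^{1/\gamma}$. Let $\iota(x)$ be the index of the cell containing $\ell x$, let $\iota(B_0)=\{\iota(y):y\in B_0\}\cap\Lambda$, and set
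\[
\eps=K/\ell,\qquad \theta=b\tau/(\beta T).
\]

\begin{lemma}\label{lconv}
Fix $b$ and $m$. Let $K,\tau,\Lambda$ depend on $T$ in such a way that $K,\tau\le T^{1/2}$, the ratio $K/\tau$ is bounded, and $\Lambda\supset\{j:|j|K\le\ell^2\}$. Then the metrics $d$ can be constructed from $\Pi$ so that the following hold for each $x\in\R$ as $T\to\infty$.
\begin{itemize}
\item[(a)] If $\sup_{i\in S_T}|\eps i-x|\to0$ and $\sup_{j\in Y_T}\dist(\eps j,B_0)\to0$, then a.s.
\[
\liminf\theta\, d(S_T,Y_T)\ge D(x,B_0).
\]
\item[(b)] $\theta\, d(\iota(x),\iota(B_0))\to D(x,B_0)$ in probability.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lmom}
Let $\Lambda=\Z$, fix $K,\tau,b,m$, and put $\rho_n=1+\max\{|j|:d(0,j)\le n\}$. For $1<p<\alpha$ we have $\E\rho_n^p\le C(1+n)^{p/\gamma}$.
\end{lemma}

These two lemmas are proved in Section \ref{s4} and Appendix \ref{aA}. The next one says that $u$ spreads no faster than a chain with $b>\beta$. Define
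\[
F(u,S)=\exp\Big(-N\int_{I(S)}u\Big).
\]

\begin{lemma}\label{lup}
Let $\Lambda=\Z$. For each $b>\beta$ there are constants $K,\tau,m$ such that, for all finite $S$, $t\ge0$ and $0<h\le\tau$,
\[
\E\big[F(u_{t+h},S)\mid\cF_t\big]\ge\hat\E F(u_t,S').
\]
\end{lemma}

For the opposite comparison the cells grow with $T$. Take
\begin{equation}\label{par}
a=\gamma/5,\qquad K=T^{1/4},\qquad \tau=K^{1+3a},\qquad \Lambda=\{j:|j|K\le\ell^2\}.
\end{equation}
These parameters satisfy the hypotheses of Lemma \ref{lconv}. Define the colonization times and the colonized sets by
\[
H_j=\inf\{t\ge1:\bar u_t(j)\ge1/4\},\qquad O_n=\{j\in\Lambda:H_j\le n\tau\}.
\]

\begin{lemma}\label{llow}
Assume \eqref{par}. For each $b<\beta$ there is an $m$ such that the following hold as $T\to\infty$.
\begin{itemize}
\item[(a)] Uniformly in $S\subset\Lambda$, $1\le n\le T^2/\tau-1$ and $G\in\cF_{n\tau}$,
\[
\P(G,\ O_{n+1}\cap S=\emptyset)\le\hat\E\,\P(G,\ O_n\cap S'=\emptyset)+o(T^{-1}).
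\]
\item[(b)] $\P(\iota(B_0)\subset O_1)\ge q-o(1)$.
\item[(c)] $\E[(1-\bar u_t(j))\one\{j\in O_n\}]\to0$, uniformly in $j\in\Lambda$ and $(n+1)\tau\le t\le T^2$.
\end{itemize}
\end{lemma}

Lemmas \ref{lup} and \ref{llow} are proved in Section \ref{s3}.

\subsection{Proof of Theorem \ref{t1}}

Let $\bar U_T(t,x)$ be the average of $u_{Tt}$ over the cell of length $T^{1/4}$ that contains $\ell x$. The main point is that
\begin{equation}\label{mom}
\lim_{T\to\infty}\E\prod_{i=1}^k\big(1-\bar U_T(t_i,x_i)\big)=1-q+q\,\P\big(D(x_i,B_0)>t_i\text{ for all }i\big)
\end{equation}
whenever $t_i>0$ and $\P(D(x_i,B_0)=t_i)=0$ for all $i$. Denote the expectation on the left by $e_T$.

\medskip
{\it Step 1: the lower bound in \eqref{mom}.} Fix $b>\beta$ and take the constants $K,\tau,m$ of Lemma \ref{lup}. Let $S_i$ index the cells of length $K$ that meet the averaging interval of $\bar U_T(t_i,x_i)$. Since $F$ decreases in $S$ and $ze^{-cz}\le1/c$, every finite $S$ satisfies
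\begin{equation}\label{insert}
\big(1-\bar U_T(t_i,x_i)\big)F(u_{Tt_i},S)\ge F(u_{Tt_i},S\cup S_i)-\frac1{NT^{1/4}} .
\end{equation}
Cut $[0,T\max_i t_i]$ into steps of length at most $\tau$, with each $Tt_i$ an endpoint, so that the number of steps before $Tt_i$ is $n_i=Tt_i/\tau+O(1)$. Start with $S=\emptyset$ at the last time and go backwards. Use \eqref{insert} at the times $Tt_i$ and Lemma \ref{lup} on each step. The factors not yet used lie in $[0,1]$ and are measurable with respect to the past. We arrive at
\[
e_T\ge\hat\E F(u_0,S_*)-o(1),
\]
with $S_*$ as in \eqref{final}. Let $Y$ index the cells that meet the support of $u_0$. Then $F(u_0,S_*)\ge1-q$ always, and $F(u_0,S_*)=1$ if $S_*\cap Y=\emptyset$. As $\theta n_i\to bt_i/\beta$, Lemma \ref{lconv}(a) and Fatou's lemma give
\[
\liminf e_T\ge1-q+q\,\P\big(D(x_i,B_0)>bt_i/\beta\text{ for all }i\big).
\]
Now let $b\downarrow\beta$.

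\medskip
{\it Step 2: the upper bound in \eqref{mom}.} Fix $b<\beta$, use the parameters \eqref{par}, and put $n_i=\lfloor Tt_i/\tau\rfloor-1$. By Lemma \ref{llow}(c),
\[
e_T\le\P\big(\iota(x_i)\notin O_{n_i}\text{ for all }i\big)+o(1).
\]
Apply Lemma \ref{llow}(a) for $n=\max_i n_i-1,\dots,1$ in turn, adding $\iota(x_i)$ to the chain when the index reaches $n_i$. There are at most $CT$ steps, so
\[
e_T\le\hat\E\,\P(O_1\cap S_*=\emptyset)+o(1),\qquad S_*=\bigcup_i\{j:d(\iota(x_i),j)\le n_i-1\}.
\]
The sets $O_1$ and $S_*$ are independent. Lemma \ref{llow}(b) and Lemma \ref{lconv}(b) therefore give
\[
\limsup e_T\le1-q+q\,\P\big(D(x_i,B_0)\ge bt_i/\beta\text{ for all }i\big).
\]
Letting $b\uparrow\beta$ completes the proof of \eqref{mom}.

\medskip
{\it Step 3: local convergence.} We have $D(x,B_0)=0$ on $B_0$, and elsewhere $D(x,B_0)$ has the law of $|x|^\gamma D(1,B_0)$. So for each $t>0$, $\P(D(x,B_0)=t)=0$ for all but countably many $x$.

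The right side of \eqref{mom} equals $\E\prod_i(1-\chi\one_{B_{t_i}}(x_i))$. Let $f_1,\dots,f_k$ be continuous with compact support. By \eqref{mom}, Fubini's theorem and dominated convergence, all joint moments of the bounded variables $\la1-\bar U_T(t_i,\cdot),f_i\ra$ converge to those of $\la1-\chi\one_{B_{t_i}},f_i\ra$. Also $\la\bar U_T(t_i,\cdot)-U_T(t_i,\cdot),f_i\ra\to0$ uniformly, since $T^{1/4}/\ell\to0$.

Hence the profiles $U_T(t_i,\cdot)$ converge jointly in law in the weak-$*$ topology on $[0,1]$-valued functions, which is compact and metrizable. If such functions converge weak-$*$ to an indicator function, then they converge in $L^1_{\rm loc}$. By Skorokhod's representation, we get convergence in law in $L^1_{\rm loc}(\R)^k$.

\medskip
{\it Step 4: tails.} Take the constants of Lemma \ref{lup} for $b=2\beta$, let $Y$ be as in Step 1, and put $n=\lceil Tt/\tau\rceil$. By concavity of $z\mapsto1-e^{-NKz}$ and iteration of Lemma \ref{lup},
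\[
(1-e^{-NK})\,\E\bar u_{Tt}(j)\le1-\E F(u_{Tt},\{j\})\le\P\big(d(j,Y)\le n\big).
\]
By Lemma \ref{lmom}, the last probability is at most $C\ell^p\dist(j,Y)^{-p}$. Summing over $j$ gives $\E\int_z^\infty U_T(t,x)\,dx\le Cz^{1-p}$ for $z\ge1$. For localized data the same bound holds on $(-\infty,-z)$. For front-like data, the mild equation gives $\E(1-u_r)\le P_r(1-u_0)$, and so
\[
\E\int_{-\infty}^0(1-u_{Tt})\,dx\le R+C(Tt)^{1/\alpha}=o(\ell).
\]
In both cases
\begin{equation}\label{tail}
\limsup_{T\to\infty}\E\int_{|x|>z}\big|U_T(t,x)-\one_{B_0}(x)\big|\,dx\le Cz^{1-p}.
\end{equation}
By Step 3 and monotone convergence, the limit profile obeys the same bound. Together with Step 3, this proves convergence in $L^1(\R)^k$. \qed

\subsection{Proof of Theorem \ref{t2}}

We need a supply of cheap routes, which will be used again in Section \ref{s4}. Put $\kappa=8^{-1/\gamma}$ and $C_1=2\kappa^{-2}$.

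\begin{lemma}\label{lbin}
For $x<y$ and $k\ge0$ there is a route $\pi_k$ from $x$ to $y$, determined by and made of edges contained in $[x,y]$, with the following properties. It has at most $2^k$ gaps, each of length at most $\kappa^k(y-x)$, and $\E w(\pi_k)\le C_1(y-x)^\gamma$.
\end{lemma}

\begin{proof}
For $k=0$ take the empty route. For $k\ge1$ put $g=y-x$, and take the lightest edge between $[x,x+\kappa g]$ and $[y-\kappa g,y]$. Its weight is exponential with rate at least $\kappa^2g^{-\gamma}$. It leaves two gaps, one in each of these intervals, and the edges inside the intervals are independent of our choice. Fill the two gaps by induction. The mean total weight is at most $\kappa^{-2}g^\gamma+2C_1(\kappa g)^\gamma\le C_1g^\gamma$.
\end{proof}

Since $g(\pi_k)\le(2\kappa)^k(y-x)\to0$, we may let $k\to\infty$ and then $\lambda\to\infty$ in \eqref{D} to get
\begin{equation}\label{ED}
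\E D(x,y)\le C_1|x-y|^\gamma .
\end{equation}
This bound remains true conditionally on any collection of edges independent of those contained in $[x,y]$.

We have $X_T/\ell=\int(U_T(1,x)-\one_{B_0}(x))\,dx$, so the convergence in law follows from Theorem \ref{t1}. The part of this integral over $[-z,z]$ is bounded. Hence \eqref{tail} gives the convergence of expectations and, taking $q>0$, the finiteness of $\E\Xi$.

By \eqref{ED}, the set $(0,\delta)\setminus B_1$ has mean measure at most $C_1\delta^{1+\gamma}$. Thus $\P(\Xi=0)\le C_1\delta^\gamma$ for every $\delta>0$, and $\Xi>0$ a.s.

Finally, fix $\delta<1/2$ with $C_1\delta^\gamma\le1/8$. With positive probability, $[0,\delta]$ is joined to each $[i,i+\delta]$, $1\le i\le n$, by an edge of weight at most $1/2$. Condition on the edges between these intervals. On this event, \eqref{ED}, the triangle inequality and Markov's inequality show that each point of $[i,i+\delta]$ lies in $B_1$ with conditional probability at least $1/2$. So the conditional mean of $\Xi$ is at least $n\delta/2$. As $n$ is arbitrary, $\Xi$ is unbounded. \qed

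\section{Estimates on the immigration}\label{s3}

Both comparisons come from one identity. Let $M=M(\psi)$ be as in \eqref{MP}, and for $t_0<t_1$ put
\[
\cE=\exp\Big(-N(M_{t_1}-M_{t_0})-\frac{N^2}2\big([M]_{t_1}-[M]_{t_0}\big)\Big).
\]
The quadratic variation is bounded, so $\E[\cE\mid\cF_{t_0}]=1$. Since $N\sigma^2=2$,
\begin{equation}\label{key}
\begin{gathered}
\frac1N\log\cE=\la u_{t_0},\psi_{t_0}\ra-\la u_{t_1},\psi_{t_1}\ra+\int_{t_0}^{t_1}\Gamma_r\,dr,\\
\Gamma_r=\la u_r,\partial_r\psi_r+\Delta_\alpha\psi_r\ra+\la u_r(1-u_r),\psi_r(1-\psi_r)\ra .
\end{gathered}
\end{equation}

\subsection{Proof of Lemma \ref{lup}}

{\it Step 1.} Let $\Theta_r(z)=ze^r/(1-z+ze^r)$ for $z\in[0,1]$. This function is concave in $z$, solves $\partial_r\Theta=\Theta(1-\Theta)$, and is at most $1\wedge e^rz$. For $\delta>0$ put $v_r=\Theta_r(P_{r+\delta}\one_{I(S)})$. Concavity gives $\Delta_\alpha\Theta_r(f)\le\Theta_r'(f)\Delta_\alpha f$, and therefore
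\[
\partial_rv_r\ge\Delta_\alpha v_r+v_r(1-v_r).
\]
Use \eqref{key} on $[t,t+h]$ with $\psi_r=v_{t+h-r}$. Then $\Gamma_r\le0$, because $u(1-u)\le u$ and $0\le\psi\le1$. Taking conditional expectations and letting $\delta\downarrow0$, we obtain
\begin{equation}\label{up1}
\E\big[F(u_{t+h},S)\mid\cF_t\big]\ge\exp\big(-N\la u_t,1\wedge e^\tau P_h\one_{I(S)}\ra\big).
\end{equation}

{\it Step 2.} Fix $\eta>0$ with $(1+\eta)\beta<b$. Recall that $p_1(z)\sim c_\alpha|z|^{-1-\alpha}$ as $|z|\to\infty$ \cite{BG60}. By scaling, $p_h(z)\le(1+o(1))hc_\alpha|z|^{-1-\alpha}$ as $|z|\to\infty$, uniformly in $h\le1$. If $|i-j|>m$, all distances between $I_i$ and $I_j$ are at least $m$ and agree up to a factor $1+O(1/m)$. So if $m$ is large and $\tau$ is small, then for all $K\ge1$, $j\notin S^+$ and $x\in I_j$,
\[
e^\tau P_h\one_{I(S)}(x)\le(1+\eta)c_\alpha\tau J(S,j)/K .
\]
The right side of \eqref{up1} is thus at least
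\begin{equation}\label{up2}
F(u_t,S^+)\exp\Big(-(1+\eta)\beta\tau\sum_{j\notin S^+}J(S,j)\,\bar u_t(j)\Big).
\end{equation}

{\it Step 3.} For $j\notin S^+$ we have $J(S,j)\le2K^{-\gamma}\le2$, so $1-e^{-b\tau J(S,j)}\ge(1-b\tau)b\tau J(S,j)$. Hence
\begin{align*}
\hat\E F(u_t,S')&=F(u_t,S^+)\prod_{j\notin S^+}\Big(1-\big(1-e^{-b\tau J(S,j)}\big)\big(1-e^{-NK\bar u_t(j)}\big)\Big)\\
&\le F(u_t,S^+)\exp\Big(-(1-b\tau)(1-e^{-NK})\,b\tau\sum_{j\notin S^+}J(S,j)\,\bar u_t(j)\Big).
\end{align*}
For $\tau$ small and $K$ large, this is at most \eqref{up2}. \qed

\subsection{Proof of Lemma \ref{llow}}

Assume \eqref{par}, and put
\[
\tau_1=K^{1+2a},\qquad L_j=\bigcup_{|i-j|\le m}I_i .
\]
We work on an event on which interfaces are not too sharp and mass is almost never lost. The following lemma is proved in Appendix \ref{aB}.

\begin{lemma}\label{lgood}
Fix $m$. There are events $\Omega_T$ with $\P(\Omega_T^c)=o(T^{-1})$ on which the following hold.
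\begin{itemize}
\item[(i)] If $1\le t\le T^2$ and $u_t$ takes the value $1/2$ in an interval $L\subset[-2\ell^2,2\ell^2]$ of length at least $1$, then $\int_Lu_t(1-u_t)\ge K^{-a}/5$.
\item[(ii)] If $j\in\Lambda$, $0\le t\le t'\le T^2$ and $t'-t\le\tau$, then
\[
\int_{L_j}u_{t'}\ge\int_{L_j}u_t+\frac12\int_t^{t'}\!\!\int_{L_j}u_r(1-u_r)\,dx\,dr-CK^{1-a}.
\]
\end{itemize}
\end{lemma}

We first show that a colony fills its neighbourhood and then persists.

\begin{lemma}\label{lfill}
On $\Omega_T$, if $j\in\Lambda$, $t\ge0$ and $\bar u_t(j)\ge1/4$, then
\[
\int_{L_j}(1-u_{t'})\le CK^{1-a}\qquad\text{for all }t'\in[t+\tau_1,T^2].
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lgood}(ii), $\int_t^{t+\tau_1}\int_{L_j}u(1-u)\le CK$. So there is a time $r\in[t+1,t+\tau_1]$ with $\int_{L_j}u_r(1-u_r)\le CK^{-2a}$. By Lemma \ref{lgood}(i), $u_r$ does not take the value $1/2$ in $L_j$.

If $u_r<1/2$ on $L_j$, then $\int_{L_j}u_r\le CK^{-2a}$. This contradicts (ii), since $\int_{L_j}u_t\ge K/4$. Hence $u_r>1/2$ on $L_j$, and $\int_{L_j}(1-u_r)\le CK^{-2a}$. Another use of (ii) gives the conclusion for $t'\in[t+\tau_1,t+\tau]$. In particular, the hypothesis holds again at time $t+\tau_1$. Since $2\tau_1\le\tau$, we can repeat the argument with the same constants.
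\end{proof}

Next we show that immigration founds colonies at the predicted rate. Let $\phi(x)=\cos^2(\pi x/2)\one_{\{|x|\le1\}}$ and $\phi_j(x)=\phi(x/K-j)$. Then $\sum_j\phi_j=1$, $\int\phi_j=K$, and $\phi_j\ge1/2$ on $I_j$. For $S\subset\Lambda$ put $\phi_S=\sum_{j\in S}\phi_j$ and $H_S=\min_{j\in S}H_j$. Define the immigration density into $S$ by
\[
\dot A_t(S)=\sum_{j\in S}\int_{|x-jK|>K}u_t(x)\int\phi_j(y)\frac{c_\alpha}{|x-y|^{1+\alpha}}\,dy\,dx .
\]

\begin{lemma}\label{lest}
Fix $\eta\in(0,1)$. The following holds for large $T$. For all $S\subset\Lambda$ and $1\le t_0\le t_1-\tau_1$ with $t_1\le T^2$, there is a random variable $\cE>0$ with $\E[\cE\mid\cF_{t_0}]=1$ such that, on $\Omega_T\cap\{H_S>t_1\}$,
\[
\log\cE\ge(1-\eta)N\Big(\la u_{t_0},\phi_S\ra+\int_{t_0}^{t_1-\tau_1}\dot A_t(S)\,dt\Big)-T^{-2}.
\]
\end{lemma}

\begin{proof}
{\it Step 1.} We have $\Delta_\alpha\phi\ge-C\phi$. For $|x|\le3/4$ this holds because $\Delta_\alpha\phi$ is bounded and $\phi$ is bounded below. For $|x|>3/4$, the second differences with $z\le1/4$ are nonnegative by convexity, and the others are at least $-2\phi(x)$. Outside the support of $\phi_j$, we have $\Delta_\alpha\phi_j(x)=c_\alpha\int\phi_j(y)|x-y|^{-1-\alpha}dy$. Therefore
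\begin{equation}\label{flux}
\la u_t,\Delta_\alpha\phi_S\ra\ge\dot A_t(S)-CK^{-\alpha}\la u_t,\phi_S\ra .
\end{equation}

{\it Step 2.} We claim that on $\Omega_T$, if $1\le t\le T^2$, $j\in\Lambda$ and $t<H_j$, then
\begin{equation}\label{poin}
\la u_t,\phi_j\ra\le CK^{1+a}\la u_t(1-u_t),\phi_j\ra .
\end{equation}
Let $\mu$ be the maximum of $\phi_j$ on $\{u_t\ge1/2\}$, with $\mu=0$ if this set is empty. Then
\[
\la u_t,\phi_j\ra\le2\la u_t(1-u_t),\phi_j\ra+2K\mu .
\]
Suppose $\mu>0$. The interval $L=\{\phi_j\ge\mu/2\}$ contains a point where $u_t\ge1/2$. It also contains $I_j$, on which the average of $u_t$ is below $1/4$. So $u_t$ takes the value $1/2$ in $L$, and Lemma \ref{lgood}(i) gives $\la u_t(1-u_t),\phi_j\ra\ge\mu K^{-a}/10$. This proves \eqref{poin}.

{\it Step 3.} Use \eqref{key} with $\psi_t=\varrho(t)\phi_S$, where
\[
\varrho(t)=(1-\eta)\exp\big(-K^{-1-3a/2}(t-t_1+\tau_1)^+\big).
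\]
Since $\psi_t\le1-\eta$, it follows from \eqref{flux} that
\[
\frac{\Gamma_t}{\varrho(t)}\ge\dot A_t(S)+\eta\la u_t(1-u_t),\phi_S\ra-\big(K^{-1-3a/2}+CK^{-\alpha}\big)\la u_t,\phi_S\ra .
\]
Recall that $\alpha=1+5a$. On $\Omega_T\cap\{H_S>t_1\}$, the bound \eqref{poin} shows that the second term dominates the third for large $T$. So $\Gamma_t\ge\varrho(t)\dot A_t(S)\ge0$ on $[t_0,t_1]$. Finally,
\[
N\la u_{t_1},\psi_{t_1}\ra\le Ne^{-K^{a/2}}K|\Lambda|\le T^{-2}.
\]
The lemma now follows from \eqref{key}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{llow}]
Choose $\eta$ with $(1-\eta)^3\beta>b$. Then choose $m$ so large that
\begin{equation}\label{mchoice}
\int\phi_j(y)|x-y|^{-1-\alpha}dy\ge(1-\eta)J_{ij}/K\qquad\text{for }x\in I_i,\ |i-j|>m .
\end{equation}
Part (c) follows at once from Lemma \ref{lfill}, applied at time $H_j$.

(a) If $O_n$ meets $S^+$, then on $\Omega_T$ Lemma \ref{lfill} shows that $O_{n+1}$ meets $S$. Suppose instead that $O_n\cap S^+=\emptyset$. On $\Omega_T$, Lemma \ref{lfill} gives $\bar u_t(i)\ge1-\eta$ for all $i\in O_n$ and $t\in[n\tau+\tau_1,T^2]$. For these $t$, \eqref{mchoice} yields
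\[
\dot A_t(S)\ge(1-\eta)^2c_\alpha J(S,O_n).
\]
Apply Lemma \ref{lest} with $t_0=n\tau$ and $t_1=(n+1)\tau$. Since $\tau_1=o(\tau)$, on $\Omega_T\cap\{O_{n+1}\cap S=\emptyset\}$ we get
\[
\log\cE\ge(1-\eta)^3\beta(\tau-2\tau_1)J(S,O_n)-T^{-2}\ge b\tau J(S,O_n)-T^{-2}.
\]
As $O_n$ and $G$ are $\cF_{n\tau}$-measurable, the conditional Markov inequality gives
\[
\P(G,\ \Omega_T,\ O_{n+1}\cap S=\emptyset)\le e^{T^{-2}}\,\E\Big[\one_G\one\{O_n\cap S^+=\emptyset\}e^{-b\tau J(S,O_n)}\Big].
\]
The last expectation equals $\hat\E\,\P(G,\ O_n\cap S'=\emptyset)$. Since $\P(\Omega_T^c)=o(T^{-1})$, this proves (a).

(b) For front-like data, $\bar u_0(j)\ge1/4$ for all $j\le0$ once $K\ge4R$. So $\iota(B_0)\subset O_1$ on $\Omega_T$, by Lemma \ref{lfill}.

For localized data, let $\eta'\in(0,1)$ and $\psi=(1-\eta')\phi_0$. Lemma \ref{lest} with $\eta'$, $S=\{0\}$, $t_0=1$ and $t_1=\tau$ gives
\[
\P(H_0>\tau)\le\E e^{-N\la u_1,\psi\ra}+o(1).
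\]
In \eqref{key} on $[0,1]$ we have $\Gamma_r\ge-\|\Delta_\alpha\psi\|_1\ge-CK^{-\gamma}$, so
\[
\E e^{-N\la u_1,\psi\ra}\le\exp\big(-N\la u_0,\psi\ra+CK^{-\gamma}\big)\longrightarrow(1-q)^{1-\eta'} .
\]
Letting $\eta'\downarrow0$ proves (b).
\end{proof}

\section{Convergence of the growth chain}\label{s4}

It remains to prove Lemma \ref{lconv}. By Lemma \ref{lbin}, closing a gap of length $g$ costs about $g^\gamma$, whereas the definition \eqref{D} controls only the sum of the gap lengths. The next lemma bridges this difference. It is the reason why the microscopic parameters disappear in the limit.

\begin{lemma}\label{lroute}
Let $x\in\R$ and $\eta>0$. With probability at least $1-\eta$, there is a route from $x$ to $B_0$ whose weight is at most $D(x,B_0)+\eta$ and whose gaps satisfy $\sum_ig_i^\gamma\le\eta$.
\end{lemma}

\begin{proof}
Write $D_\lambda$ and $D$ for the distances from $x$ to $B_0$. By \eqref{ED}, $D<\infty$ a.s.

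{\it Step 1.} Choose a route $\pi=\pi^\lambda$ from $x$ to $B_0$ with $w(\pi)+\lambda g(\pi)\le D_\lambda+1/\lambda$. By erasing loops, we may assume that its edges are distinct. We may also assume that every edge, of length $z$ and weight $w$, satisfies $w\le\lambda z$, since otherwise deleting it lowers the cost. From $D_{\lambda/2}\le w(\pi)+\lambda g(\pi)/2$ we get
\begin{equation}\label{smallgap}
\lambda g(\pi)\le2\big(D_\lambda-D_{\lambda/2}+1/\lambda\big)\longrightarrow0\qquad\text{a.s. as }\lambda\to\infty .
\end{equation}

{\it Step 2.} Fix $Q\ge1$, put $\delta=(1-\gamma)e^{-2Q}/32$, and define $r$ by $\lambda r^{1-\gamma}=\delta$. Call an edge \emph{short} if its length is at most $r$, and \emph{long} otherwise. Set
\[
f(z,w)=\begin{cases}(e^{2Qz/r}-1)\one_{\{w\le\lambda z\}},&z\le r,\\ \exp\big(1-44r^{-\gamma}w/Q\big),&z>r.\end{cases}
\]
With $y_0=x$, define
\[
\Sigma=\sum_{n\ge0}\ \sum\ \prod_{i=1}^ne^{-Q|x_i-y_{i-1}|/r}f(|x_i-y_i|,w_i).
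\]
The inner sum is over all sequences of $n$ distinct edges with orientations $x_i\to y_i$, and $w_i$ are their weights. The term $n=0$ equals $1$. The multivariate Mecke formula \cite[Chapter 4]{LP17} gives $\E\Sigma=\sum_{n\ge0}\zeta^n$, where
\[
\zeta=\frac{4r}Q\int_0^\infty\!\!\int_0^\infty f(z,w)\,dw\,\frac{dz}{z^{1+\alpha}}\le\frac{8e^{2Q}\lambda r^{1-\gamma}}{1-\gamma}+\frac{4e}{44}\le\frac12 .
\]
For short edges we used $e^v-1\le ve^v$. Thus $\Sigma\ge1$ and $\E\Sigma\le2$ for every $\lambda$.

{\it Step 3.} Let $\nu$ be the number of long edges of $\pi$, and let $s$ be the total length of its short edges. Keep all the long edges and any subset of the short ones. The resulting sequence contributes to $\Sigma$, and its gaps have total length at most $g(\pi)+s$. Summing over the subsets gives
\[
\Sigma\ge e^{-Q(g(\pi)+s)/r}\exp\big(\nu-44r^{-\gamma}w(\pi)/Q\big)\,e^{2Qs/r}.
\]
Take logarithms and multiply by $r^\gamma$ to obtain
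\begin{equation}\label{count}
r^\gamma\nu+Qr^{\gamma-1}s\le Qr^{\gamma-1}g(\pi)+44w(\pi)/Q+r^\gamma\log\Sigma .
\end{equation}

{\it Step 4.} Delete all short edges from $\pi$. The new route has weight at most $D+1/\lambda$, and it has $\nu+1$ gaps of total length at most $g(\pi)+s$. Since $g^\gamma\le r^\gamma+r^{\gamma-1}g$, these gaps satisfy
\[
\sum_ig_i^\gamma\le r^\gamma(\nu+1)+r^{\gamma-1}(g(\pi)+s).
\]
As $\lambda\to\infty$ we have $r\to0$, and $r^{\gamma-1}g(\pi)=\lambda g(\pi)/\delta\to0$ by \eqref{smallgap}. So \eqref{count} bounds the last display by $44D/Q$ plus a term that tends to $0$ in probability. Choose first $Q$ and then $\lambda$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lconv}]
For $|i-j|>m$, let $w_{ij}$ be the least weight of an edge of $\Pi$ between $I_i/\ell$ and $I_j/\ell$. These variables are independent and exponential, with rates $\ell^\gamma J_{ij}=\beta TJ_{ij}$. So we may take $\omega_{ij}=\lceil w_{ij}/\theta\rceil$. The hypotheses give
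\[
\eps\ge1/\ell,\qquad\theta\le CT^{-1/2},\qquad\eps/\theta\le CT/\ell\to0 .
\]

(a) A lattice path from $S_T$ to $Y_T$ with passage time $n$ has at most $n$ steps. Replace each step of length greater than $m$ by the edge that attains $w_{ij}$, and omit the other steps. This gives a route from $x$ to $B_0$ with weight at most $\theta n$ and total gap length at most $m\eps n+o(1)$. Hence, for every fixed $\lambda$,
\[
D_\lambda(x,B_0)\le(1+\lambda m\eps/\theta)\,\theta\,d(S_T,Y_T)+o(1).
\]
Let $T\to\infty$ and then $\lambda\to\infty$.

(b) By (a), only the upper bound is needed. Write $D=D(x,B_0)$ and fix $\eta\in(0,1/2)$. Independently colour each edge red with probability $\eta$ and blue otherwise. Let $D'$ be the distance from $x$ to $B_0$ defined from the blue edges. Multiplying the blue weights by $1-\eta$, or the red weights by $\eta$, produces a copy of $\Pi$. Thus $D'\ge D$, and $D'$ has the law of $D/(1-\eta)$. By \eqref{ED},
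\[
\P(D'>D+\sqrt\eta)\le C\sqrt\eta .
\]
By Lemma \ref{lroute}, with probability at least $1-\eta$ there is a blue route $\pi$ from $x$ to $B_0$ with $w(\pi)\le D'+\eta$ and $\sum_ig_i^\gamma\le\eta^3$. Choose it as a function of the blue edges, independently of $T$, and let $n$ be its number of gaps.

Let $k$ be the least integer with $\kappa^k\le\eps$. Then $2^k=\kappa^{-k\gamma/3}\le C\ell^{\gamma/3}\le CT^{1/3}$. Fill each gap of $\pi$ with a red route $\pi_k$ from Lemma \ref{lbin}. Given the blue edges, the mean added weight is at most $C_1\eta^{-1}\sum_ig_i^\gamma\le C_1\eta^2$. So the added weight exceeds $\eta$ with probability at most $C_1\eta$.

The resulting route $\pi^*$ has at most $n2^k$ gaps, each of length at most $\eps$. It stays in a bounded set that does not depend on $T$, so the cells it visits belong to $\Lambda$ for large $T$. On the lattice, each gap costs at most $1$ and each edge of weight $w$ costs at most $w/\theta+1$. Therefore
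\[
\theta\,d(\iota(x),\iota(B_0))\le w(\pi^*)+2\theta n2^k\le w(\pi^*)+CnT^{-1/6}.
\]
It follows that
\[
\limsup_{T\to\infty}\P\big(\theta\,d(\iota(x),\iota(B_0))>D+\sqrt\eta+3\eta\big)\le C\sqrt\eta .
\]
Letting $\eta\downarrow0$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS05} S.~R. Athreya and J.~M. Swart. Branching-coalescing particle systems. \emph{Probab. Theory Related Fields} 131 (2005), 376--414.

\bibitem{Bis04} M. Biskup. On the scaling of the chemical distance in long-range percolation models. \emph{Ann. Probab.} 32 (2004), 2938--2977.

\bibitem{BG60} R.~M. Blumenthal and R.~K. Getoor. Some theorems on stable processes. \emph{Trans. Amer. Math. Soc.} 95 (1960), 263--273.

\bibitem{BH07} D. Brockmann and L. Hufnagel. Front propagation in reaction-superdiffusion dynamics: taming L\'evy flights with fluctuations. \emph{Phys. Rev. Lett.} 98 (2007), 178301.

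\bibitem{CR13} X. Cabr\'e and J.-M. Roquejoffre. The influence of fractional diffusion in Fisher-KPP equations. \emph{Comm. Math. Phys.} 320 (2013), 679--722.

\bibitem{CD16} S. Chatterjee and P.~S. Dey. Multiple phase transitions in long-range first-passage percolation on square lattices. \emph{Comm. Pure Appl. Math.} 69 (2016), 203--256.

\bibitem{DFH23} J. Ding, Z. Fan and L.-J. Huang. Uniqueness of the critical long-range percolation metrics. arXiv preprint, 2023.

\bibitem{HF14} O. Hallatschek and D.~S. Fisher. Acceleration of evolutionary spread by long-range dispersal. \emph{Proc. Natl. Acad. Sci. USA} 111 (2014), E4911--E4919.

\bibitem{HM22} J. Hong and L. Mytnik. Exceptional times for the instantaneous propagation of superprocess. arXiv preprint, 2022.

\bibitem{HM26} J. Hong and L. Mytnik. Exceptional times of compact support for $\alpha$-stable superprocesses. arXiv:2610.34757, 2026.

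\bibitem{HO26} T. Hughes and M. Ortgiese. A compact support property for infinite-dimensional SDEs with H\"older continuous coefficients. arXiv:2603.29442, 2026.

\bibitem{JS15} G.~S. Jacobs and T.~J. Sluckin. Long-range dispersal, stochasticity and the broken accelerating wave of advance. arXiv:1511.09347, 2015.

\bibitem{LP17} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{Mol72} D. Mollison. The rate of spatial propagation of simple epidemics. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, Vol.~3 (1972), 579--614.

\bibitem{MMQ11} C. Mueller, L. Mytnik and J. Quastel. Effect of noise on front propagation in reaction-diffusion equations of KPP type. \emph{Invent. Math.} 184 (2011), 405--453.

\bibitem{MMR21} C. Mueller, L. Mytnik and L. Ryzhik. The speed of a random front for stochastic reaction-diffusion equations with strong noise. \emph{Comm. Math. Phys.} 384 (2021), 699--732.

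\bibitem{MS95} C. Mueller and R.~B. Sowers. Random travelling waves for the KPP equation with noise. \emph{J. Funct. Anal.} 128 (1995), 439--498.

\bibitem{Shi94} T. Shiga. Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \emph{Canad. J. Math.} 46 (1994), 415--437.

\end{thebibliography}

\appendix

\section{Proof of Lemma \ref{lmom}}\label{aA}

Condition on the chain started from $\{0\}$ up to step $n$. Write $\rho=\rho_n$ and $V=(\rho_{n+1}-\rho-m)^+$. For integers $z\ge1$,
\[
\P(V\ge z)\le C\sum_{|i|<\rho}\ \sum_{|j|\ge\rho+z}|i-j|^{-1-\alpha}\le C\min\big(z^{-\gamma},\rho z^{-\alpha}\big).
\]
Hence $\E V\le C\rho^{1-\gamma}$ and, since $p<\alpha$, $\E V^p\le C\rho^{p-\gamma}$. Using $(\rho+y)^p\le\rho^p+C(\rho^{p-1}y+y^p)$ with $y=m+V$, we bound the conditional mean of $\rho_{n+1}^p$ by $\rho^p+C\rho^{p-\gamma}$. By Jensen's inequality, the numbers $y_n=\E\rho_n^p$ satisfy
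\[
y_{n+1}\le y_n+Cy_n^{1-\gamma/p}.
\]
Concavity of $y\mapsto y^{\gamma/p}$ then gives $y_{n+1}^{\gamma/p}\le y_n^{\gamma/p}+C$. As $y_0=1$, the lemma follows. \qed

\section{Proof of Lemma \ref{lgood}}\label{aB}

(i) Let $t,t'\ge1$ with $h=|t-t'|\le1$, and let $|x-x'|\le1$. Write the mild equation from time $(t\wedge t')-1$. Its coefficients are bounded. By scaling, $\|\partial_xp_r\|_1\le Cr^{-1/\alpha}$ and $\|\partial_rp_r\|_1\le C/r$. By Plancherel's theorem,
\[
\int_0^\infty\|p_r(x-\cdot)-p_r(x'-\cdot)\|_2^2\,dr\le C|x-x'|^\gamma,\qquad
\int_0^\infty\|p_{r+h}-p_r\|_2^2\,dr+\int_0^h\|p_r\|_2^2\,dr\le Ch^{\gamma/\alpha}.
\]
Burkholder's inequality therefore gives, for every $k\ge2$,
\[
\E|u(t,x)-u(t',x')|^k\le C_k\big(h^{\gamma/(2\alpha)}+|x-x'|^{\gamma/2}\big)^k .
\]
By Kolmogorov's criterion, the $(\gamma/5)$-H\"older norm of $u$ on a unit square in $[1,\infty)\times\R$ has moments of all orders, bounded uniformly over the squares.

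Only polynomially many squares in $T$ are needed to cover $[1,T^2]\times[-2\ell^2,2\ell^2]$. By Markov's inequality with a large moment, outside an event of probability $o(T^{-1})$ we have $|u_t(x)-u_t(y)|\le1/8$ throughout this region whenever $|x-y|\le K^{-a}$. If $u_t$ takes the value $1/2$ in $L$, then $u_t(1-u_t)\ge15/64>1/5$ on a subinterval of $L$ of length $K^{-a}$. This proves (i).

\medskip
(ii) Put $\delta=K^{1-a}$. For $j\in\Lambda$ take a smooth $\psi$ with $\one_{L_j}\le\psi\le1$ that vanishes at distance $\delta$ or more from $L_j$, and satisfies $\|\psi'\|_1\le C$ and $\|\psi''\|_1\le C/\delta$. Then
\[
\|\Delta_\alpha\psi\|_1\le C\int_0^\infty\min(z^2/\delta,z)\frac{dz}{z^{1+\alpha}}\le C\delta^{-\gamma}.
\]
Since $\gamma=5a$, we have $\tau\delta^{-\gamma}=K^{1-2a+a\gamma}\le K^{1-a}$.

Let $M=M(\psi)$ and $Q_{t,t'}=\int_t^{t'}\la u_r(1-u_r),\psi\ra\,dr$. Then $[M]_{t'}-[M]_t\le\sigma^2Q_{t,t'}$ and $[M]_{T^2}\le T^3$. Write $M$ as a time change of a Brownian motion $\mathsf B$. By a union bound over pairs of integer times and the maximal inequality, outside an event of probability at most $CT^6e^{-cK^{1/2}}$,
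\[
|\mathsf B_v-\mathsf B_{v'}|\le K^{1/4}(1+|v-v'|)^{1/2}\qquad\text{for all }v,v'\le T^3 .
\]
In that case, for all $0\le t\le t'\le T^2$,
\[
|M_{t'}-M_t|\le K^{1/4}(1+\sigma^2Q_{t,t'})^{1/2}\le\tfrac12Q_{t,t'}+CK^{1/2}.
\]
For $t'-t\le\tau$, \eqref{MP} now gives
\[
\la u_{t'},\psi\ra\ge\la u_t,\psi\ra+\tfrac12Q_{t,t'}-CK^{1-a}.
\]
Finally, $|\la u_r,\psi\ra-\int_{L_j}u_r|\le2\delta$ and $\psi\ge\one_{L_j}$. A union bound over $j\in\Lambda$ proves (ii). \qed

\end{document}
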